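# Surface-order asymptotics and fluctuations for the Wiener sausage among Poissonian obstacles

Claude

*Autonomous unpublished manuscript*

**Abstract.** Brownian motion in $\mathbb R^d$, $d\ge2$, conditioned to survive until time $t$ among Poissonian obstacles, localizes on the scale $n=t^{1/(d+2)}$. Fukushima proved that its Wiener sausage has volume $vn^d+o(n^d)$. Under a mild regularity condition on the obstacles, we replace $o(n^d)$ by the optimal $O(n^{d-1})$, prove Gaussian moderate deviations, and show that the variance in the plane is of exact order $\sqrt t$. For arbitrary obstacles, we prove the Donsker–Varadhan asymptotics with the optimal error $O(n^{d-1})$ and extend Fukushima's large deviation principle. For convex hard obstacles, we prove a central limit theorem in every dimension, for almost every intensity and outside a set of times of finite logarithmic measure.

## 1. Introduction

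### 1.1 The model

Let $d\ge2$ and let $Z$ be standard Brownian motion started at $0$. A *shape* is a function $U:\mathbb R^d\to[0,\infty]$ of one of two kinds.

* A *soft* shape is bounded, measurable, compactly supported and not a.e. zero. Put $A_t^U(x)=\int_0^tU(Z_r-x)\,dr$.
* A *hard* shape is $U=\infty\cdot1_K$ with $K$ compact and nonpolar. Put $A_t^U(x)=\sup_{r\le t}U(Z_r-x)$.

Define
$$\Phi_t^U=\int_{\mathbb R^d}\big(1-e^{-A_t^U(x)}\big)\,dx .$$
For a nonpolar compact set $F$, the volume of the Wiener sausage,
$$\mathcal V_t=|Z[0,t]+F|,$$
equals $\Phi_t^U$ for the hard shape with $K=-F$.

Fix shapes $U_1,\dots,U_k$ and a probability vector $(p_j)$. Obstacles of shape $U_j$ are centred at the points of independent Poisson processes of intensities $\nu p_j$. With $\Phi_t=\sum_jp_j\Phi_t^{U_j}$, the annealed survival probability and the law of the surviving path are
$$S(\nu,t)=E[e^{-\nu\Phi_t}],\qquad dQ_{\nu,t}=S(\nu,t)^{-1}e^{-\nu\Phi_t}\,dP .$$
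The model of [7] has one soft and one hard shape.

Let $\lambda_*$ be the principal Dirichlet eigenvalue of $-\frac12\Delta$ in the ball of unit volume. Put
$$n=t^{1/(d+2)},\qquad \gamma=\gamma(\nu)=\min_{x>0}(\nu x+\lambda_*x^{-2/d})=\gamma(1)\nu^{2/(d+2)},$$
$$v=\gamma'(\nu),\qquad \sigma^2=-\gamma''(\nu),\qquad I(x)=\nu x+\lambda_*x^{-2/d}-\gamma .$$

### 1.2 Known results

Donsker and Varadhan [6] proved that $\log S\sim-\gamma n^d$. Sznitman [14, Theorem 4.5.6] showed that
$$-Cn^{d-1}\le\log S+\gamma n^d\le n^{d-\delta}$$
for some $\delta>0$. A correction of order $n^{d-1}$ was predicted by Lubensky [10]. Sznitman [13] and Povel [11] proved that the path is confined to a ball of volume $vn^d+O(n^{d-\delta})$.

Fukushima [7, Theorem 2] proved that $n^{-d}\mathcal V_t\to v$ in probability. For purely hard obstacles with $F\subset-K$, he proved a large deviation principle with speed $n^d$ and rate $I$. He also showed that it can fail in the upper tail when $F$ is large.

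For the lattice model, Bolthausen [2] ($d=2$), Berestycki and Cerf [1], and Ding, Fukushima, Sun and Xu [4] proved that the range fills a ball. The results of [4] determine its volume up to $O(n^{d-\delta})$. They also bound its boundary by $n^{d-1}(\log n)^C$, which gives surface-order control up to logarithmic factors. Fluctuations in dimension one are treated by Bouchot [3]. I know of no earlier fluctuation theorem for $d\ge2$.

### 1.3 New results

Throughout, $t$ is large and $Q=Q_{\nu,t}$. Constants may depend on $d$, the shapes and $F$. They are uniform in $(p_j)$ and in $\nu$ ranging over compact subsets of $(0,\infty)$.

**Theorem 1.** For arbitrary shapes,
$$\log S(\nu,t)=-\gamma n^d+O(n^{d-1}).\tag{1.1}$$
Moreover, for every shape $U$ there is $\epsilon>0$ such that
$$Q\big[\exp(\epsilon|\Phi_t^U-\Phi_t|)\big]\le e^{Cn^{d-1}}.\tag{1.2}$$

By (1.2), the layer between two sausages of fixed radii has volume $O(n^{d-1})$. This is a continuum form of the boundary bound of [4], with no logarithm.

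Call a shape $U$ *regular* if every point has a neighbourhood $\mathcal U$ for which there are an open ball $\Gamma\subset\mathbb R^d$ and $s_0>0$ with
$$U(z+s\xi)\ge e^{-s}U(z)\qquad(z\in\mathcal U,\ \xi\in\Gamma,\ 0\le s\le s_0).\tag{1.3}$$
This is a cone condition. It holds for $\infty\cdot1_K$ when $K$ is the closure of a bounded Lipschitz domain, such as a convex body. It also holds for $h1_K$ with such a $K$ and a strictly positive Lipschitz function $h$.

**Theorem 2.** Let $F$ be any nonpolar compact set. There is $\theta_0>0$ such that, for each $M>0$ and uniformly in $\theta\in[-M,\theta_0]$,
$$\log Q[e^{\theta\mathcal V_t}]=\big(\gamma(\nu)-\gamma(\nu-\theta)\big)n^d+O(n^{d-1}).$$
If the obstacle shapes are regular, the error is $O(1+|\theta|n^{d-1})$.

**Corollary 3.** For arbitrary shapes and any nonpolar compact $F$:

(a) $Q(|\mathcal V_t-vn^d|>Cn^{d-1/2})\le e^{-n^{d-1}}$.

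(b) There is $x_0>v$ such that $n^{-d}\mathcal V_t$ satisfies the large deviation upper and lower bounds, with speed $n^d$ and rate $I$, for all Borel subsets of $(0,x_0)$.

If the obstacle shapes are regular, then also:

(c) $Q[\exp(|\mathcal V_t-vn^d|/n^{d-1})]\le C$.

(d) If $n^{d-1}\ll x_t\ll n^d$, then $\log Q\big(\pm(\mathcal V_t-vn^d)\ge x_t\big)\sim-x_t^2/(2\sigma^2n^d)$.

(e) If $d=2$, then $c\sqrt t\le\operatorname{Var}_Q\mathcal V_t\le C\sqrt t$.

The order $n^{d-1}$ in (1.1) and in (c) cannot be improved in general; see Section 7.

**Theorem 4.** Let the obstacles be hard, with a single convex body $K$, and let $F=-K$. For Lebesgue-a.e. $\nu>0$ there is a set $\mathcal X_\nu\subset[1,\infty)$ with $\int_{\mathcal X_\nu}dt/t<\infty$ such that, as $t\to\infty$ outside $\mathcal X_\nu$,
$$\frac{\mathcal V_t-Q[\mathcal V_t]}{n^{d/2}}\ \Longrightarrow\ \mathcal N(0,\sigma^2),$$
with convergence of all moments.

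We do not prove that the exceptional sets in Theorem 4 can be removed, or that the error in (1.1), divided by $n^{d-1}$, converges.

**Method and credit.** Theorem 1 rests on a deterministic eigenvalue inequality. Combining coarse graining with the Faber–Krahn inequality goes back to [6, 14], and level sets of eigenfunctions are used by Ding and Xu [5]. Estimate (3.3) is an analytic form of the idea in [4] of bounding the boundary by the flux of killed particles. Adding auxiliary obstacles to compute Laplace transforms is taken from [7]. The fluctuation results come from Brownian scaling together with an approximate joint convexity of $\log S$ in $(\nu,t)$, proved in Section 5.

## 2. Preliminaries

Fix $b\ge\sqrt d$ such that all shapes under consideration are supported in the open ball $B(0,b)$. We use the standard bound
$$E\exp\big(s\,|Z[0,t]+\bar B(0,b)|\big)\le e^{C(s,b)t}\qquad(s>0,\ t\ge1).\tag{2.1}$$
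It follows from subadditivity in $t$, because the number of successive unit displacements before time $1$ has superexponential tails.

The path stays in the centred ball of volume $vn^d$ with probability at least $\exp(-t\lambda_*(vn^d)^{-2/d})$. On that event $\Phi_t\le vn^d+Cn^{d-1}$. Hence
$$S(\nu,t)\ge\exp(-\gamma n^d-Cn^{d-1}).\tag{2.2}$$

For a cube $q$, write $2q$ and $3q$ for its concentric dilates. A *box* is an open cube $D$ whose side $\Lambda$ is a power of $2$ in $[t^3,t^4]$. We take $\Lambda\asymp t^{7/2}$, so that $D$ and $2D$ remain boxes when $t$ changes by a bounded factor.

Let $\omega$ denote the obstacle configuration, or its set of centres, and let $\mathbb E$ be the expectation over $\omega$. Let $O$ be $D$ minus the hard obstacles, and let $V$ be the sum of the soft ones. The operator $H=-\frac12\Delta+V$ has form domain $H_0^1(O)$. Functions are extended by zero, and we write
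$$\mathcal E(f;B)=\int_B\big(\tfrac12|\nabla f|^2+Vf^2\big),\qquad\mathcal E(f)=\mathcal E(f;\mathbb R^d).$$
The eigenvalues of $H$ are $\lambda_1\le\lambda_2\le\cdots$, taken to be infinite if $O=\emptyset$. Put
$$Y(\omega,t)=(1,e^{-tH}1)\le|D|e^{-t\lambda_1}.$$
By translation invariance,
$$\mathbb EY=E\big[e^{-\nu\Phi_t}\,|\{x:x+Z[0,t]\subset D\}|\big].$$
Since $P(\sup_{r\le t}|Z_r|>t^2)\le Ce^{-ct^3}$, the bound (2.2) gives
$$|D|^{-1}\mathbb EY(\omega,t)=S(\nu,t)\,(1+O(1/t)).\tag{2.3}$$

There is $C_0$, depending only on $b$ and the shapes, such that
$$\int_{B(x,b)}f^2\le C_0\,\mathcal E(f;B(x,b))\qquad(x\in\omega,\ f\in H_0^1(O)).\tag{2.4}$$
Otherwise Rellich's theorem would give a sequence converging in $H^1(B(0,b))$ to a nonzero constant $f$ that either vanishes quasi-everywhere on a nonpolar set or satisfies $\int Uf^2=0$. Both are impossible.

## 3. A deterministic eigenvalue inequality

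Starting from $D$, repeatedly split a cube into its $2^d$ dyadic children, making $k$ splits in all. Keep some of the final cubes and call their union $\mathcal A$ a *$k$-coded set*. The tree has $1+2^dk$ vertices, each labelled split, kept or discarded. Listing the labels in depth-first order shows that there are at most $3^{1+2^dk}$ such sets.

With $\beta=2^d\log3+\log2$, define
$$G(\omega)=\max\{\nu|\mathcal A|-\beta k:\ k\ge0,\ \mathcal A\text{ is $k$-coded},\ \mathcal A\cap\omega=\emptyset\}\ \ge0 .$$
Since $\mathcal A$ contains no centre with probability $e^{-\nu|\mathcal A|}$,
$$\mathbb Ee^{G}\le\sum_{k\ge0}3^{1+2^dk}e^{-\beta k}=6.\tag{3.1}$$

**Proposition 5.** Let $D$ be a box. Let a locally finite set $\omega$, an open set $O\subset D$ and a locally bounded $V\ge0$ satisfy (2.4). Then, for large $t$,
$$G+t\lambda_1\ge\gamma n^d-Cn^{d-1},\qquad G+t\lambda_2\ge(\gamma+c_0)n^d .$$
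The constants $C,c_0>0$ and the threshold for $t$ depend only on $d,\nu,b,C_0$.

*Proof.* Call $u\in H_0^1(O)$ a *$\lambda$-subsolution* if $u\ge0$ and $e^{-sH}u\ge e^{-s\lambda}u$ for all $s>0$. The positive and negative parts of an eigenfunction with eigenvalue at most $\lambda$ are $\lambda$-subsolutions. So are positive linear combinations of subsolutions.

Differentiating at $s=0$ gives $\mathcal E(u,f)\le\lambda(u,f)$ for $0\le f\in H_0^1(O)$. Since $e^{s\Delta/2}u\ge e^{-sH}u$, we also have $-\frac12\Delta u\le\lambda u$ weakly on $\mathbb R^d$.

Let $u$ be a $\lambda$-subsolution with $\int u^2=t$, and assume that $G+t\lambda\le2\gamma n^d$. In particular $\lambda\le2\gamma n^{-2}$. Put
$$m(s)=|\{u>s\}|,\qquad m_*=\frac{\gamma n^d-t\lambda}{\nu},\qquad X=G-\nu m_*,\qquad J=n^{d-1}+n^{-2}\int u .$$

*Step 1: Faber–Krahn.* For $f\in H^1(\mathbb R^d)$, the Faber–Krahn inequality gives
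$$\tfrac12\|\nabla f\|_2^2+\nu|\{f\ne0\}|\ge\gamma\|f\|_2^{2d/(d+2)}.$$
Take $f=(u-s)_+$. Then $\frac12\|\nabla f\|_2^2\le t\lambda$ and $\|f\|_2^2\ge t-2s\int u$. Since $x^{d/(d+2)}\ge x$ on $[0,1]$,
$$m(s)\ge m_*-C_1sJ\qquad(s>0).\tag{3.2}$$
Thus $y(\theta):=m(\theta)-m_*+C_1J$ is nonnegative for $0<\theta\le1$.

*Step 2: a function of small energy.* Fix $\theta\in(0,1]$. Call a cube $q$ *lit* if $\operatorname{ess\,sup}_qu>\theta$. Write $\operatorname{av}$ for an average. If $q$ has side at most $n$, the local maximum principle for subsolutions [8, Theorem 4.1, with exponent $1/2$] gives
$$\operatorname{ess\,sup}_qu^{1/2}\le C_2\operatorname{av}_{3q}u^{1/2},\qquad C_2\ge1.$$
Set $\kappa=(4C_2)^{-2}$ and
$$g=\psi(u),\qquad\psi(s)=\big((s/\theta)^{1/4}-\kappa^{1/4}\big)_+ .$$
Let $h(s)=\int_0^s\psi'^2$. Then $h\le C/\theta$, and $\psi(s)^2\le sh(s)$ by Cauchy–Schwarz. Therefore
$$\mathcal E(g)\le\mathcal E(u,h(u))\le\lambda\int uh(u)\le CJ/\theta.\tag{3.3}$$

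Write $e_q=\mathcal E(g;3q)$. Let $q$ be lit, with side $r\le n$. Since $(u/\theta)^{1/2}\le2g^2+2\kappa^{1/2}$,
$$\operatorname{av}_{3q}g^2\ge1/(4C_2).\tag{3.4}$$
Let $m_q=|\{g>0\}\cap3q|$. If $m_q\le\frac12|3q|$, the Sobolev–Poincaré inequality with exponent $2d/(d+2)$ and Hölder's inequality give $\int_{3q}g^2\le Cm_q^{2/d}e_q$. So, in all cases,
$$e_q\le w\ \text{ and }\ 1\le w\le r^d\quad\Longrightarrow\quad m_q\ge c\,r^d/w.\tag{3.5}$$

If $q$ has side $2^j\ge b$ and contains a point $x\in\omega$, then
$$\operatorname{av}_{3q}g^2\le Cj^2e_q.\tag{3.6}$$
Indeed, (2.4) bounds the average of $g$ over $B(x,b)$ by $Ce_q^{1/2}$. By Poincaré's inequality and $d\ge2$, each of the $O(j)$ doublings leading from this ball to $3q$ changes the average by at most $Ce_q^{1/2}$. Poincaré's inequality on $3q$ then gives (3.6).

*Step 3: counting cubes.* Call a cube *active* if it is lit and meets $\omega$. Let $N_j$ be the number of active dyadic subcubes of $D$ of side $2^j$. At each scale the cubes $3q$ have bounded overlap. By (3.3), (3.4) and (3.6),
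$$N_j\le Cj^2J/\theta\qquad(b\le2^j\le n).\tag{3.7}$$

We need a bound that is summable in $j$. At most $CJ/(\theta j^2)$ cubes of side $2^j$ have $e_q>j^2$. For any other active cube of side $2^j\le n$, (3.5) and (3.6) give
$$m_q\ge c2^{jd}j^{-2},\qquad|\{g>j^4\}\cap3q|\le C2^{jd}j^{-4}.$$
So, when $j$ exceeds a constant, $3q$ contains volume at least $c2^{jd}j^{-2}$ of the set $\{\kappa\theta<u\le16j^{16}\}$. By (3.2), this set has volume at most $y(\kappa\theta)+Cj^{16}J$. Hence
$$N_j\le\frac{CJ}{\theta j^2}+Cj^22^{-jd}\big(y(\kappa\theta)+j^{16}J\big).\tag{3.8}$$

There are $O(\log n)$ scales with $2^j>n$. At these scales, $N_j$ is at most the number of lit cubes of the dyadic side lying in $(n/2,n]$. Use (3.3), and (3.5) with $w=\sqrt n$. Since $m(\kappa\theta)\le y(\kappa\theta)+Cn^d$ and $J\ge n$, we get
$$N_j\le\frac{CJ}{\theta\sqrt n}+Cn^{1/2-d}m(\kappa\theta)\le Cn^{-1/2}\big(J/\theta+y(\kappa\theta)\big).\tag{3.9}$$

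By (3.8) and (3.9), we can fix a constant $j_1$ with $2^{j_1}\ge b$ such that, for large $t$ and all $\theta\in(0,1]$,
$$\beta\sum_{j>j_1}N_j\le CJ/\theta+\tfrac\kappa2\nu\,y(\kappa\theta).$$

*Step 4: coding and iteration.* Starting from $D$, split every active cube of side larger than $2^{j_1}$. Keep the final cubes that do not meet $\omega$. A discarded cube is either unlit, or active with side $2^{j_1}$. By (3.7), the kept volume is at least $m(\theta)-CJ/\theta$. The definition of $G$ now gives
$$\nu y(\theta)\le X+CJ/\theta+\tfrac\kappa2\nu\,y(\kappa\theta).$$
The function $y$ is bounded, because $m\le|D|$. Iterating along $\theta,\kappa\theta,\kappa^2\theta,\dots$ yields
$$\nu y(\theta)\le\frac{X}{1-\kappa/2}+\frac{CJ}\theta.\tag{3.10}$$

Since $X\le\gamma n^d$, it follows that $m(\theta)\le\min(|D|,\,Cn^d+CJ/\theta)$. Hence
$$\int u\le\sqrt{t\,m(1)}+\int_0^1m(\theta)\,d\theta\le Cn(n^d+J)+CJ\log t .$$
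Inserting this in the definition of $J$ gives $J\le Cn^{d-1}$ for large $t$. Then (3.10) with $\theta=1$ becomes
$$G+t\lambda-\gamma n^d=X\ge\tfrac12\nu\,y(1)-Cn^{d-1}.\tag{3.11}$$

*Step 5: conclusion.* Each assertion is trivial if its left side exceeds $2\gamma n^d$. For the first, apply (3.11) to a nonnegative ground state $\phi_1$, suitably normalized, and use $y(1)\ge0$.

For the second, there are nonzero $\lambda_2$-subsolutions $u',u''$ with $u'u''=0$. Take the two parts of the second eigenfunction $\phi_2$ if it changes sign. Otherwise take $\phi_1$ and $|\phi_2|$, whose product vanishes by orthogonality. Normalize both to have squared norm $t/2$, and let $u=u'+u''$. Applying Step 1 separately to $(u'-1)_+$ and $(u''-1)_+$ gives
$$t\lambda_2+\nu m(1)\ge2\gamma(t/2)^{d/(d+2)}-CJ .$$
Thus $\nu y(1)\ge(2^{2/(d+2)}-1)\gamma n^d-Cn^{d-1}$, and (3.11) finishes the proof. ∎

Combining Proposition 5 with (3.1),
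$$\mathbb Ee^{-t\lambda_1}\le e^{-\gamma n^d+Cn^{d-1}},\qquad\mathbb Ee^{-t\lambda_2}\le6e^{-(\gamma+c_0)n^d}.\tag{3.12}$$
Together with (2.2) and (2.3), this proves (1.1).

## 4. The boundary layer: proof of (1.2)

Applying (1.1) to the single shape $U$ gives
$$Q[e^{\nu(\Phi_t-\Phi_t^U)}]=E[e^{-\nu\Phi_t^U}]/S(\nu,t)\le e^{Cn^{d-1}}.$$
Let $\mathcal W_t=Z[0,t]+\bar B(0,b)$ and $\Sigma=|\mathcal W_t|-\Phi_t$. Since $\Phi_t^U-\Phi_t\le\Sigma$, it remains to prove that $Q[e^{c\Sigma}]\le e^{Cn^{d-1}}$ for some $c>0$.

*Step 1: reduction to an operator norm.* Call a unit lattice cube *occupied* if it meets $\omega$. In this section $\sum_q$ runs over occupied cubes, and $x_q$ is the centre of $q$. Let $M_t$ be the number of occupied cubes meeting $\mathcal W_t$. Let $\chi_t$ be the probability of survival given the path and $\omega$.

Fix the path and weight the law of $\omega$ by $\chi_t$. The centres then form a Poisson process of intensity $\nu\sum_jp_je^{-A_t^{U_j}}\le\nu$, whose mass in $\mathcal W_t$ is $\nu\Sigma$. So $M_t$ has mean at least $c\Sigma$, and Jensen's inequality gives
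$$\mathbb E[\chi_te^{\epsilon M_t}]\ge e^{-\nu\Phi_t+c\epsilon\Sigma}.$$

Let $\tau=t/\lfloor t\rfloor\in[1,2]$, and define an operator on $L^2(D)$ by
$$T_\epsilon f(x)=E_x\big[\chi_\tau e^{\epsilon M_\tau}f(Z_\tau);\ Z[0,\tau]\subset D\big].$$
Its kernel is nonnegative, and symmetric by time reversal. The count $M$ is subadditive in time. Integrate over the starting point as in (2.3), and bound the contribution of $\{\sup_{r\le t}|Z_r|>t^2\}$ by (2.1) and Cauchy–Schwarz. This gives
$$E[e^{-\nu\Phi_t+c\epsilon\Sigma}]\le2\,\mathbb E\|T_\epsilon\|^{\lfloor t\rfloor}+e^{-t}.\tag{4.1}$$
We will compare $T_\epsilon$, for small $\epsilon$, with a model having weaker obstacles.

*Step 2: estimates near obstacles.* Let $f\ge0$ be supported in $D$, with $\|f\|_2=1$. Put
$$\mathsf P=e^{\tau\Delta/2},\qquad\rho=\|f-\mathsf Pf\|_2,\qquad\Theta=(f,(\mathsf P-T_0)f),\qquad w(x)=\sum_qe^{-\alpha|x-x_q|^2},$$
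where $\alpha\in(0,1]$ is a small constant. The function $w$ is bounded uniformly in $\omega$.

For $\epsilon\le1$ we have $e^{\epsilon M_\tau}-1\le\epsilon e^{M_\tau}\sum_q1\{q\cap\mathcal W_\tau\ne\emptyset\}$. Cauchy–Schwarz, (2.1) and Gaussian tails give $E_x[e^{\epsilon M_\tau}-1]\le C\epsilon w(x)$. By symmetry and $2f(x)f(y)\le f(x)^2+f(y)^2$,
$$(f,(T_\epsilon-T_0)f)\le C\epsilon\int wf^2.\tag{4.2}$$

Started in an occupied cube, the particle is killed before time $1/2$ with probability at least $c$. Indeed, for a single obstacle, the probability of being killed within time $1/4$ is not a.e. zero as a function of the starting point, so its convolution with the heat kernel is continuous and positive. We may also require $|Z_{1/2}-Z_0|\le C$. By the Markov property at time $1/2$, the kernel of $\mathsf P-T_0$ is at least $c$ on $q\times q$. Thus
$$\Theta\ge c\sum_q\Big(\int_qf\Big)^2.$$

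Fix an integer $l\ge8/\alpha$. Since $f\ge0$, comparison of Gaussian kernels gives, for all $x$,
$$e^{-\alpha|x-x_q|^2/4}\,\mathsf Pf(x)\le C\int e^{-\alpha|y-x_q|^2/8}f(y)\,dy\le C\int_q\mathsf P^lf .$$
Square this, multiply by $e^{-\alpha|x-x_q|^2/2}$, integrate in $x$ and sum over $q$. Since $\|\mathsf P^lf-f\|_2\le l\rho$, we get $\int w(\mathsf Pf)^2\le C(\Theta+\rho^2)$. Hence
$$\int w(\mathsf Pf)^2+\int wf^2\le C(\Theta+\rho^2).\tag{4.3}$$

*Step 3: comparison.* The inequality $1-e^{-x}\ge xe^{-2x}+(1-e^{-x})^2$ and the spectral theorem give
$$(f,(1-\mathsf P)f)\ge\tfrac\tau2\|\nabla\mathsf Pf\|_2^2+\rho^2 .$$
Let $\mathcal O$ be the union of the occupied cubes. By (4.2) and (4.3), for small constants $\epsilon,\delta>0$,
$$1-(f,T_\epsilon f)\ge\tau\Big(\tfrac12\|\nabla\mathsf Pf\|_2^2+\delta\int_{\mathcal O}(\mathsf Pf)^2\Big)+\tfrac14\rho^2 .$$

Let $\lambda'$ be the principal Dirichlet eigenvalue of $-\frac12\Delta+\delta1_{\mathcal O}$ in $2D$, and put $\hat\lambda=\min(\lambda',2\gamma n^{-2})$. Let $0\le\zeta\le1$ equal $1$ on $D$ and vanish outside $2D$, with $|\nabla\zeta|\le C/\Lambda$. Then $\|\zeta\mathsf Pf-f\|_2\le\rho$. Using $\zeta\mathsf Pf$ as a test function for $\lambda'$,
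$$1-(f,T_\epsilon f)\ge\tau\hat\lambda(1-2\rho)+\tfrac14\rho^2-C/\Lambda\ge\tau\hat\lambda-Cn^{-4}.$$
The norm of $T_\epsilon$ is the supremum of $(f,T_\epsilon f)$ over such $f$. So
$$\|T_\epsilon\|^{\lfloor t\rfloor}\le\exp(-t\hat\lambda+Cn^{d-2}).$$

The potential $\delta1_{\mathcal O}$ satisfies (2.4), by Poincaré's inequality. Proposition 5 and (3.1) therefore give $\mathbb Ee^{-t\hat\lambda}\le e^{-\gamma n^d+Cn^{d-1}}$. Insert this in (4.1) and divide by $S(\nu,t)$, using (2.2). This completes the proof of Theorem 1. ∎

## 5. Approximate convexity in intensity and time

Keep $D$ fixed and define the smooth function
$$L(\nu,t)=\log\big(|D|^{-1}\mathbb EY(\omega,t)\big).$$
Let $\langle\cdot\rangle$ be the expectation for the law of $\omega$ weighted by $Y$. Put
$$\bar\lambda=-\partial_t\log Y\ge\lambda_1,\qquad\varphi(\omega,t)=\int\Big(1-\frac{Y(\omega+z,t)}{Y(\omega,t)}\Big)dz .$$
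Here $z$ is an added obstacle, whose centre is integrated over $2D$ and whose shape is averaged with the weights $p_j$. Thus $\varphi$ is the mean of $\Phi_t$ for a path started uniformly in $D$ and conditioned to stay in $D$ and survive in $\omega$.

Differentiation gives $L_\nu=-\langle\varphi\rangle$ and $L_t=-\langle\bar\lambda\rangle$, and
$$L_{\nu\nu}\ge\operatorname{Var}\varphi,\qquad L_{tt}\ge\operatorname{Var}\bar\lambda,\qquad L_{\nu t}=\operatorname{Cov}(\varphi,\bar\lambda)-\langle\partial_t\varphi\rangle .$$
The first inequality holds because $L_{\nu\nu}$ is the variance of $\Phi_t$ under the joint law, and $\varphi$ is its conditional mean. The second holds because $\log Y$ is convex in $t$. Define
$$\mathcal B=\nu t\langle\partial_t\varphi\rangle,\qquad\mathcal D=\langle\nu\varphi+t\bar\lambda\rangle-\gamma n^d .$$
Then, for all real $a,a'$,
$$a^2\nu^2L_{\nu\nu}+2aa'\nu tL_{\nu t}+a'^2t^2L_{tt}\ge-2aa'\mathcal B.\tag{5.1}$$

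**Lemma 6.** $-1\le\mathcal B\le2\mathcal D+Cn^{d-1}$.

*Proof.* Let
$$\mathcal G=\{t\lambda_1\le2\gamma n^d,\ \ t(\lambda_2-\lambda_1)\ge c_0n^d/2\}.$$
By (3.12), $\mathbb E[(1+t\lambda_1)e^{-t\lambda_1};\mathcal G^c]\le e^{-(\gamma+c)n^d}$. Adding an obstacle does not decrease $\lambda_1$. So, by the eigenfunction expansion, each of $Y$, $Y\varphi$, $Yt\bar\lambda$ and $Yt|\partial_t\varphi|$ is at most $t^C(1+t\lambda_1)e^{-t\lambda_1}$. By (2.2) and (2.3), $\mathcal G^c$ contributes $O(e^{-cn^d})$ to every average in the lemma.

Fix $\omega\in\mathcal G$. Let $\phi_1\ge0$ be the normalized ground state and put $a_1=(\phi_1,1)^2$. We have
$$e^{-\lambda_1}=(\phi_1,e^{-H}\phi_1)\le(2\pi)^{-d/2}a_1,$$
so $a_1\ge1$ for large $t$. By the spectral gap, for $s\in[t/2,t]$,
$$Y(\omega,s)=a_1e^{-s\lambda_1}(1+\eta(s)),\qquad|\eta(s)|+|\eta'(s)|\le e^{-cn^d}.$$
The function $s\mapsto a_1^{-1}e^{s\lambda_1}Y(\omega+z,s)$ is a positive mixture of nonincreasing exponentials, of total mass at most $|D|$. It follows that $\varphi(\omega,\cdot)$ is within $O(e^{-cn^d})$, in $C^1[t/2,t]$, of a nondecreasing concave function. Up to errors $O(e^{-cn^d})$, we therefore have
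$$0\le t\,\partial_t\varphi(\omega,t)\le2\big(\varphi(\omega,t)-\varphi(\omega,t/2)\big).\tag{5.2}$$

Apply Jensen's inequality to the conditioned path, and drop the survival weight from the numerator. With (1.1), this gives
$$e^{-\nu\varphi(\omega,t/2)/2}\le\frac{|D|\,S(\nu/2,t/2)}{Y(\omega,t/2)}\le\exp\big(\tfrac12t\lambda_1-\tfrac12\gamma n^d+Cn^{d-1}\big).$$
Hence $\nu\varphi(\omega,t/2)\ge\gamma n^d-t\bar\lambda-Cn^{d-1}$. Insert this in (5.2) and average. ∎

**Proposition 7.** $|\mathcal D|+|\mathcal B|\le Cn^{d-1}$.

*Proof.* For $x\in[1/2,2]$, let $f(x)=L(x\nu,xt)+x\gamma n^d$. The function $\gamma(\nu)t^{d/(d+2)}$ is homogeneous of degree one in $(\nu,t)$. So $|f|\le Cn^{d-1}$ by (1.1) and (2.3), and $xf'(x)=-\mathcal D(x\nu,xt)$. By (5.1) and Lemma 6,
$$x^2f''\ge4xf'-Cn^{d-1},\qquad\text{and hence}\qquad(x^{-4}f')'\ge-Cn^{d-1}.$$
By the mean value theorem, $|f'|\le Cn^{d-1}$ at some point of $(1/2,1)$ and at some point of $(1,2)$. Integrating the differential inequality between these points and $1$ gives $|f'(1)|\le Cn^{d-1}$. This bounds $\mathcal D$, and Lemma 6 then bounds $\mathcal B$. ∎

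Write
$$R(\nu,t)=\log S(\nu,t)+\gamma(\nu)t^{d/(d+2)}.$$
Proposition 7 and (2.3) imply
$$|R(x\nu,xt)-R(\nu,t)|\le C|x-1|n^{d-1}+C/t\qquad(1/2\le x\le2).\tag{5.3}$$

## 6. Dilating the obstacles

Put $U_a=a^{-2}U(\cdot/a)$.

**Lemma 8.** If $U$ is regular, there are shapes $U^+$ and $U^-$ such that, for $a$ near $1$ and every continuous path,
$$\Phi_t^{U_a}-\Phi_t^U\le C|a-1|\,\big(\Phi_t^{U^+}-\Phi_t^{U^-}\big).$$

*Proof.* Let $s=C'|a-1|$ with $C'$ large. If $\xi$ is the centre of the ball $\Gamma$ in (1.3), then locally $z+s\xi\in z/a+s\Gamma$. By (1.3) and compactness of the support, for every set $\mathcal U$ of sufficiently small diameter there is therefore a vector $\xi$, with $|\xi|\le C$, such that
$$\max(U(z),U_a(z))\le e^{2s}U(z+s\xi)\qquad(z\in\mathcal U).\tag{6.1}$$

Partition $\mathbb R^d$ into cubes of a small fixed side, and fix one cube $q$. Only boundedly many cubes $q'$ can contribute to $A_t^U$ or $A_t^{U_a}$ on $q$. For each of them, define $A_{q'}$ like $A_t^U$, using only the times at which $Z_r\in q'$. Take $\xi$ from (6.1) for $\mathcal U=q'-q$, and put
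$$f_{q'}(x)=e^{-A_{q'}(x)/2},\qquad g_{q'}(x)=f_{q'}(x-s\xi)^{e^{2s}}.$$
On $q$, (6.1) gives $g_{q'}\le f_{q'}$ and $e^{-A_t^{U_a}}\ge\prod g_{q'}^2$. Hence
$$e^{-A_t^U}-e^{-A_t^{U_a}}\le\prod f_{q'}^2-\prod g_{q'}^2\le2e^{-A_t^U/2}\sum_{q'}(f_{q'}-g_{q'}).$$
Since $0\le f_{q'}\le1$ and $g_{q'}(x)\ge f_{q'}(x-s\xi)-Cs$, we have $\int_q(f_{q'}-g_{q'})\le Cs$. Therefore
$$\Phi_t^{U_a}-\Phi_t^U\le Cs\sum_q\sup_qe^{-A_t^U/2},$$
where the sum is over the cubes within a fixed distance of the path.

By (1.3), $U\ge2c$ on some ball $B(y_0,2r_0)$. Let $U^-=c1_{B(y_0,r_0)}$, and take the cubes of diameter less than $r_0$. Then $A_t^U(x)/2\ge A_t^{U^-}(x')$ whenever $x$ and $x'$ lie in the same cube. So, for a large constant $b'$, the last sum is at most
$$C\int_{Z[0,t]+\bar B(0,b')}e^{-A_t^{U^-}}=C\big(\Phi_t^{U^+}-\Phi_t^{U^-}\big),$$
where $U^+=\infty\cdot1_{\bar B(0,b')}$. ∎

Suppose that all obstacle shapes are regular, and let $\Phi_t^{(a)}=\sum_jp_j\Phi_t^{(U_j)_a}$. Brownian scaling gives $E\exp(-\nu\Phi_t^{(a)})=S(a^d\nu,a^{-2}t)$. This change of parameters preserves $\gamma(\nu)t^{d/(d+2)}$. By Jensen's inequality, Lemma 8 and (1.2),
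$$R(a^d\nu,a^{-2}t)-R(\nu,t)\ge-\nu\,Q[\Phi_t^{(a)}-\Phi_t]\ge-C|a-1|n^{d-1}.$$
The same bound at $(a^d\nu,a^{-2}t)$, with dilation $1/a$, gives the matching upper bound. Now apply (5.3) at $(a^d\nu,a^{-2}t)$ with $x=a^2$. For $\nu'=a^{d+2}\nu$ near $\nu$, we obtain
$$|R(\nu',t)-R(\nu,t)|\le C|\nu'-\nu|\,n^{d-1}+C/t.\tag{6.2}$$

## 7. Proofs of Theorem 2 and Corollary 3

**Proof of Theorem 2.** For $\theta<\nu$,
$$Q_{\nu,t}[e^{\theta\mathcal V_t}]=\frac{S(\nu-\theta,t)}{S(\nu,t)}\;Q_{\nu-\theta,t}\big[e^{\theta(\mathcal V_t-\Phi_t)}\big].$$
Let $\theta_0$ be small and $|\theta|\le\theta_0$. By (1.2) and Jensen's inequality, the logarithm of the last factor has absolute value at most $C(|\theta|/\epsilon)n^{d-1}$. The ratio is estimated by (1.1), or by (6.2) in the regular case.

For $\theta\in[-M,-\theta_0]$, the quantity $Ee^{-\nu\Phi_t+\theta\mathcal V_t}$ is the survival probability after adding hard obstacles $-F$ at intensity $|\theta|$. Apply (1.1) to this model. In this range the two stated errors have the same order. ∎

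**Proof of Corollary 3.** By Theorem 2, for small $\theta$,
$$\log Q[e^{\theta(\mathcal V_t-vn^d)}]=\tfrac12\sigma^2\theta^2n^d\,(1+O(\theta))+\text{error},$$
where the error is $O(n^{d-1})$ in general and $O(1+|\theta|n^{d-1})$ for regular shapes.

(a) Take $\theta=\pm n^{-1/2}$ and apply Chebyshev's inequality.

(b) Let $x_0=\gamma'(\nu-\theta_0/2)$. Every $x\in(0,x_0]$ equals $\gamma'(\nu-\theta)$ for some $\theta<\theta_0$, and then $I(x)=\theta x-\gamma(\nu)+\gamma(\nu-\theta)$. Chebyshev's inequality with this $\theta$ gives the upper bound on each side of $v$. The limit in Theorem 2 is differentiable at $\theta$, so $n^{-d}\mathcal V_t\to x$ in probability under $Q$ tilted by $e^{\theta\mathcal V_t}$. Undoing the tilt gives the lower bound.

(c) Take $\theta=\pm n^{1-d}$, and note that $\theta^2n^d\le1$.

(d) Take $\theta=sx_t/n^d$ for fixed $s\in\mathbb R$. The error is $O(1+x_t/n)=o(x_t^2/n^d)$. The Gärtner–Ellis theorem applies at speed $x_t^2/n^d$, with limit $\sigma^2s^2/2$.

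(e) Let $X_t=(\mathcal V_t-vn^2)/n$. For each fixed $s$ and all large $t$,
$$\big|\log Q[e^{sX_t}]-\sigma^2s^2/2\big|\le C(1+|s|),$$
with $C$ independent of $s$. So $X_t$ is tight with bounded exponential moments, and every subsequential limit satisfies the same inequality. No constant random variable satisfies it for all $s$. Hence $\operatorname{Var}X_t$ is bounded above and away from zero. ∎

**Optimality.** Take hard unit balls as obstacles. Let $\mathcal V_t$ and $\mathcal V_t'$ be the volumes of the sausages of radii $1$ and $1+r$. The Brunn–Minkowski inequality gives $\mathcal V_t'-\mathcal V_t\ge cr\,\mathcal V_t^{1-1/d}$. By (b), this is at least $crn^{d-1}$ outside an event of probability $e^{-cn^d}$, with $c$ independent of $r$.

Fix $r$ large. By (c), $Q[\mathcal V_t']\ge vn^d+n^{d-1}$. By (1.1), the survival probability among balls of radius $1+r$ is
$$S(\nu,t)\,Q\big[e^{-\nu(\mathcal V_t'-\mathcal V_t)}\big]\le\exp(-\gamma n^d-n^{d-1}).$$
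So the order $n^{d-1}$ is attained in both (c) and (1.1).

## 8. Proof of Theorem 4

Here $\Phi_t=\mathcal V_t$. After a translation, $0$ is an interior point of $F$.

*Step 1: exact convexity under dilation.* For compact $X$, the volume $|X+rF|$ is a concave function of $r^d$. This is due to Kneser [9] for balls and Stachó [12] for symmetric bodies. We recall the argument, which needs no symmetry.

Suppose first that $X=\{x_i\}$ is finite. Assign each point $y$ to the first index minimizing the $F$-gauge of $y-x_i$. By the triangle inequality, the resulting cell $\mathcal C_i$ is star-shaped about $x_i$. We have
$$|X+rF|=\sum_i|\mathcal C_i\cap(x_i+rF)|.$$
In polar coordinates, each term is an integral of functions of the form $\min(c_1r^d,c_2)$, so it is concave in $r^d$. For general $X$, take increasing finite subsets with dense union. The limiting volume is concave in $r^d$, hence continuous, and it lies between $|X+r'F|$ and $|X+rF|$ for every $r'<r$. It therefore equals $|X+rF|$.

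By scaling and Hölder's inequality,
$$x\longmapsto\log S(x\nu,x^{-2/d}t)=\log E\exp\big(-\nu|Z[0,t]+x^{1/d}F|\big)\quad\text{is convex.}\tag{8.1}$$

*Step 2: smoothing.* Let $T$ be a large power of $2$ and $N=T^{1/(d+2)}$. Put
$$\ell_T(\nu,s)=N^{-d}\log S(\nu,sT),\qquad\ell(\nu,s)=-\gamma(\nu)s^{d/(d+2)}.$$
All estimates below, including $L^1$ norms, are on compact subsets of $(0,\infty)^2$.

By (1.1), $|\ell_T-\ell|\le C/N$. By (2.3), $\ell_T$ is within $CN^{-2d-2}$ of $N^{-d}L(\nu,sT)$. By (5.1) and Proposition 7, the latter function has Hessian at least $-(C/N)\mathrm{Id}$. Being bounded, it is also locally Lipschitz, uniformly in $T$.

Let $\eta=N^{-d-1/2}$. Let $\zeta$ be a fixed smooth bump density rescaled to $[1-\eta,1+\eta]$, and set
$$\bar\ell(\nu,s)=\iint\ell_T(a\nu,a's)\,\zeta(a)\zeta(a')\,da\,da' .$$
Since $\eta^{-2}N^{-2d-2}=1/N$,
$$|\bar\ell-\ell_T|\le CN^{-d-1/2},\qquad\nabla^2\bar\ell\ge-(C/N)\,\mathrm{Id}.\tag{8.2}$$
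Put $g=\bar\ell-\ell$. Then $|g|\le C/N$ and $\nabla^2g\ge-C\,\mathrm{Id}$, which together imply $|\nabla g|\le CN^{-1/2}$.

*Step 3: convergence of the Hessian in $L^1$.* Consider the linearly independent vector fields $e=(\nu,s)$ and $e'=(\nu,-2s/d)$. Since $\ell$ is homogeneous of degree one, $\nabla^2\ell(e,\cdot)=0$. So (8.2) gives
$$\nabla^2g(e,e)\ge-C/N .$$
The smoothing preserves (8.1), and $\ell$ is constant along the curves in (8.1). Differentiating twice along these curves gives
$$\nabla^2g(e',e')+\tfrac2d\big(\tfrac2d+1\big)s\,\partial_sg\ge0 .$$

Both inequalities have the form $\mathcal Lg\ge-C/N$, where $\mathcal L$ is a fixed differential operator with smooth coefficients. For a smooth compactly supported $\psi\ge0$, integration by parts gives
$$\int\psi\,|\mathcal Lg|\le\int g\,\mathcal L^*\psi+C/N\le C/N .$$
Hence
$$\|\nabla^2\bar\ell(e,e)\|_{L^1}\le C/N,\qquad\|\nabla^2g(e',e')\|_{L^1}\le CN^{-1/2}.$$
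In particular $\|\nabla^2\bar\ell(e',e')\|_{L^1}\le C$. Apply Cauchy–Schwarz to the nonnegative form $\nabla^2\bar\ell+(C/N)\mathrm{Id}$, and then to the integral. This gives
$$\|\nabla^2g(e,e')\|_{L^1}=\|\nabla^2\bar\ell(e,e')\|_{L^1}\le CN^{-1/2}.$$
All entries of $\nabla^2g$ are now controlled. In particular,
$$\|\partial_\nu^2g\|_{L^1}\le CN^{-1/2}.\tag{8.3}$$

*Step 4: the Laplace transform.* For $T\le t<2T$, put $\mu=-N^d\partial_\nu\bar\ell(\nu,t/T)$ and
$$\delta(\nu,t)=\sup_{|z|\le1}\Big|\log Q_{\nu,t}\big[e^{z(\mathcal V_t-\mu)/n^{d/2}}\big]-\tfrac12\sigma^2z^2\Big| .$$
Let $h=zn^{-d/2}$. Since $Q_{\nu,t}[e^{h\mathcal V_t}]=S(\nu-h,t)/S(\nu,t)$, Taylor's formula and (8.2) give
$$\log Q_{\nu,t}[e^{h(\mathcal V_t-\mu)}]=N^d\int_0^h(h-r)\,\partial_\nu^2\bar\ell(\nu-r,t/T)\,dr+O(N^{-1/2}).$$
The contribution of $\ell$ is $\frac12\sigma^2z^2+O(n^{-d/2})$. Therefore
$$\delta(\nu,t)\le CN^{-1/2}+CN^{d/2}\int_{|r|\le N^{-d/2}}|\partial_\nu^2g(\nu-r,t/T)|\,dr .$$
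By (8.3), for $0<\nu_1<\nu_2$,
$$\int_{\nu_1}^{\nu_2}\int_T^{2T}n^{1/4}\,\delta(\nu,t)\,\frac{dt}t\,d\nu\le CN^{-1/4}.$$
The right side is summable over dyadic $T$. So, for a.e. $\nu$, the set $\mathcal X_\nu$ of large times with $\delta(\nu,t)>n^{-1/4}$ satisfies $\int_{\mathcal X_\nu}dt/t<\infty$.

Outside $\mathcal X_\nu$, the moment generating function of $(\mathcal V_t-\mu)/n^{d/2}$ converges on $[-1,1]$ to that of $\mathcal N(0,\sigma^2)$. This gives convergence in law and of all moments. In particular $Q[\mathcal V_t]-\mu=o(n^{d/2})$, so we may centre at the mean. ∎
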